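\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pu}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Vol}{\textup{Vol}}
\newcommand{\Cov}{\textup{Cov}}
\newcommand{\Var}{\textup{Var}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[On the isotropy constant near the cube]
{On the isotropy constant of symmetric convex bodies near the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cube is a strict local maximizer of the isotropy constant among symmetric convex bodies, in a neighbourhood which does not depend on the dimension. If $K\subset\R^n$ is symmetric and its relative distance in volume to the parallelepipeds is $d\le c$, then $(\sqrt{12}\,L_K)^n\le 1-cd$, where $c>0$ is a numerical constant.
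\end{abstract}

\maketitle

\section{Introduction}

The symmetric strong slicing conjecture says that among centrally symmetric convex bodies the isotropy constant $L_K$ (defined at the end of this section) is largest for the cube, where it equals $1/\sqrt{12}$. This is true in the plane \cite{BB} and open in higher dimensions. Here we solve the local form of the problem in all dimensions.\medskip

B.~Klartag and J.~Lehec \cite{KL} proved that $L_K$ is bounded, and a recent preprint of OpenAI \cite{OA} shows that simplices maximize it among all convex bodies. For symmetric bodies C.~Kipp and E.~Milman \cite{KM} prove $L_K\le e^{-1.0704}$, and they report that a computer-assisted refinement reaches $e^{-1.22825}\approx 0.2928$. The conjectured value is $0.2886\ldots$, so these bounds leave a factor exponential in $n$ in $L_K^n$. They do not compare the cube with its neighbours.\medskip

The work on local maximizers has produced necessary conditions: see S.~Campi, A.~Colesanti and P.~Gronchi \cite{CCG}, L.~Rademacher \cite{R}, M.~Meyer and S.~Reisner \cite{MR} and C.~Kipp \cite{K1,K2}. In \cite{K1} it is shown that a zonotope with a cubical zone which is a local maximizer in the symmetric class has to be a cube, and the conjecture is verified for zonotopes with at most $n+1$ generators. We know of no earlier proof that the cube is a local maximizer for $n\ge3$. For the Mahler volume the analogous local statement was proved by F.~Nazarov, F.~Petrov, D.~Ryabogin and A.~Zvavitch \cite{NPRZ}, in a neighbourhood which depends on $n$.\medskip

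For a symmetric convex body $K\subset\R^n$ put
\[
d(K)=\inf_P\frac{\Vol_n(K\triangle P)}{\Vol_n(P)},
\]
where $P$ runs over the symmetric parallelepipeds. This is a linear invariant, and it vanishes only for parallelepipeds. Our main result (Theorem~\ref{main}) is that
\[
\big(\sqrt{12}\,L_K\big)^n\le 1-c\,d(K)\qquad\text{whenever } d(K)\le c,
\]
where $c>0$ is a numerical constant. No inclusion between $K$ and a parallelepiped is assumed. The constant $c$ we obtain is very small, and we do not prove the global conjecture.\medskip

The paper is organized as follows. Section 2 contains the tools. They concern the rate at which the measure of a convex subset of the cube grows under dilation, written as an integral over the facets of the cube (Proposition~\ref{tool}). A log-concave function which is close to $1$ and has a small rate is close to an affine function (Corollary~\ref{affine}). The idea of combining a dilation inequality with coordinatewise influences of a convex set is due, for the Gaussian measure, to A.~De, S.~Nadimpalli and R.~Servedio \cite{DNS}.\medskip

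Section 3 treats bodies contained in the cube (Proposition~\ref{inner}). To first order the isotropy constant is unchanged when opposite facets are translated or tilted, so no numerical factor can be lost. We freeze the coordinates which are close to $\pm1$ and apply the Efron--Stein decomposition to them, and we use Section 2 for the remaining ones. This gives the sharp constant, and near equality forces $K$ to be close to another parallelepiped.\medskip

In Section 4 we cut off the part of $K$ lying outside a slightly larger box, and we deduce the main theorem and the local maximality of the cube (Corollary~\ref{local}).\medskip

In the last section we use that $c$ does not depend on $n$ to pass to measures. The sharp entropy bound for even log-concave densities, proved on the line in \cite{MNT}, holds in all dimensions within a fixed $L_1$-distance of the uniform density on a parallelepiped (Corollary~\ref{entropy}).\medskip

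Symmetric always means symmetric about the origin. If $\Cov(K)$ is the covariance matrix of the uniform probability on $K$, the isotropy constant is given by $L_K^{2n}=\det\Cov(K)/\Vol_n(K)^2$. We write $Q=Q_n=[-1,1]^n$, $\lambda=2^{-n}\Vol_n$, and
\[
\Lambda(K)=2+\int_K\big(3|x|^2-n-2\big)\,d\lambda .
\]
Thus $\Lambda(Q)=0$. The integrand is the first variation of the isotropy constant used in \cite{R}. We have $(12L_K^2)^n=\det(3\Cov(K))/\lambda(K)^2$. From $\log\det A\le \textup{tr}A-n$ and $\log v\ge 1-1/v$ we get, for every symmetric convex body,
\begin{equation}\label{linear}
2n\log\big(\sqrt{12}\,L_K\big)\le \frac{\Lambda(K)}{\lambda(K)} .
\end{equation}

The letters $c,C$ denote positive numerical constants which may change from line to line. We use the following standard facts (see \cite{BGVV}). Marginals of log-concave functions are log-concave. A log-concave probability density on $\R$ with mean $z$ and variance $\sigma^2$ is at least $c/\sigma$ on $[z-c\sigma,z+c\sigma]$. A log-concave probability density on $\R^2$ is at most $C(\det\Cov)^{-1/2}$. If $Y$ is uniform on a cube $Q_m$, then $\E e^{\langle a,Y\rangle}\le e^{|a|^2/2}$ and $\Pu\{\langle a,Y\rangle\ge c|a|\}\ge c$. Finally, the inequality of Lov\'asz and Simonovits \cite{LS} states that for a log-concave probability $\mu$ and a symmetric convex set $B$,
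\begin{equation}\label{LS}
1-\mu(tB)\le\big(1-\mu(B)\big)^{(t+1)/2},\qquad t\ge1 .
\end{equation}

\section{Dilations of convex subsets of the cube}

In this section $Y$ is uniform on $Q_m$. Conditioning on $Y_j=t$ means replacing the $j$-th coordinate of $Y$ by $t$, so it makes sense for every real $t$. For a bounded Borel function $G$ on $\R^m$ define
\[
\Phi(G)=\sum_{j=1}^m\Big(\E G(Y)-\tfrac12\E[G(Y)\mid Y_j=1]-\tfrac12\E[G(Y)\mid Y_j=-1]\Big),
\]
with $\Phi=0$ if $m=0$. Decompose $Q_m$ into the cones over its facets. Then $Y=r\Theta$, where $\Theta$ is uniform on $\partial Q_m$ and $r$ is independent of $\Theta$ with density $mr^{m-1}$ on $[0,1]$. Hence
\begin{equation}\label{cone}
\Phi(G)=m\,\E\Big[\int_0^1G(r\Theta)\,mr^{m-1}dr-G(\Theta)\Big].
\end{equation}

Let $A\subset\R^m$ be a compact convex set, possibly empty and not necessarily symmetric. Put
\[
q=\Pu\{Y\notin A\},\qquad \mu=1-q,\qquad h_j(t)=\Pu\{Y\in A\mid Y_j=t\}.
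\]
Each $h_j$ is log-concave and has mean value $\mu$ on $[-1,1]$.

\begin{proposition}\label{tool}
With this notation,
\begin{enumerate}
\item[(a)] $\Phi(\one_A)\ge -C$;
\item[(b)] if $q\le 1/6$, then $\Phi(\one_A)\ge\frac14\,q\log(1/q)\ge q/3$;
\item[(c)] for $1\le t\le 4/3$,
\[
\sum_{j=1}^m\sqrt q\,\Big(2\sqrt q-\sqrt{1-h_j(t)}-\sqrt{1-h_j(-t)}\Big)\le Cq\log(e/q).
\]
\end{enumerate}
\end{proposition}

The proof needs three lemmas. The first is the usual level-one inequality and the second is a classical comparison by sign changes.

\begin{lemma}\label{bary}
If $\Pu\{Y\in B\}=\tau>0$, then $|\E[Y\mid Y\in B]|^2\le 2\log(1/\tau)$.
\end{lemma}
\begin{proof}
Let $z=\E[Y\mid Y\in B]$. By Jensen's inequality $\tau e^{|z|^2}\le\E e^{\langle z,Y\rangle}\le e^{|z|^2/2}$.
\end{proof}

\begin{lemma}\label{expo}
Let $h$ be log-concave on $\R$. Suppose that its restriction to $[-1,1]$ has mean value $\mu>0$ and barycenter $z$. Then
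\[
3\int_{-1}^1t^2h(t)\,dt\le(1+Cz^2)\int_{-1}^1h(t)\,dt .
\]
If $|z|\le1/2$, there is $\beta$ with $|\beta|\le C|z|$ and $h(t)\le\mu e^{\beta t}$ for all $|t|\ge1$.
\end{lemma}
\begin{proof}
The first claim is trivial for $|z|>1/2$. Otherwise define $\beta$ by $z=\coth\beta-1/\beta$, so that $|\beta|\le C|z|$, and let $g(t)=\mu\frac{\beta}{\sinh\beta}e^{\beta t}\le\mu e^{\beta t}$. Then $h-g$ is orthogonal to the affine functions on $[-1,1]$, and $\{h>g\}$ is an interval.

If $h=g$ almost everywhere on $[-1,1]$, then $h\le g$ everywhere by log-concavity. If not, orthogonality forces the endpoints $t_1<t_2$ of this interval to lie in $(-1,1)$. Then $h\le g$ for $|t|\ge1$, and $\int_{-1}^1(t-t_1)(t-t_2)(h-g)\le0$. In both cases the second moment of $h$ on $[-1,1]$ is at most that of $g$. After normalization the latter is a smooth even function of $\beta$ which equals $1/3$ at $0$.
\end{proof}

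If $\mu>0$, let $z=\E[Y\mid Y\in A]$ and $J=\{j: |z_j|>1/2\}$. If $\mu=0$, let $J=\{1,\dots,m\}$.

\begin{lemma}\label{offcenter}
$\displaystyle\sum_{j\in J}\ \sup_{|t|\le4/3}h_j(t)\le C$.
\end{lemma}
\begin{proof}
For $0<\kappa\le1$ let $J_\kappa$ be the set of $j\in J$ such that $h_j(t_j)\ge\kappa$ for some $|t_j|\le4/3$. It suffices to prove $|J_\kappa|\le C\log(e/\kappa)$ and to integrate in $\kappa$.

For $j\in J_\kappa$ let $z^j$ be the conditional mean of $Y$ given $Y_j=t_j$ and $Y\in A$. By Lemma~\ref{bary}, at most $32\log(1/\kappa)$ indices $l\ne j$ have $|z^j_l|>1/4$. We may assume $|J_\kappa|>1+64\log(1/\kappa)$. Then there are $j\ne l$ in $J_\kappa$ with $|z^j_l|\le1/4$ and $|z^l_j|\le1/4$.

The function $F(a,b)=\Pu\{Y\in A\mid Y_j=a,Y_l=b\}\le1$ is log-concave. The probability density on $[-1,1]$ proportional to $F(t_j,\cdot)$ is at most $1/(2\kappa)$, so its standard deviation lies in $[c\kappa,1]$. Its mean is $z^j_l$. Therefore $F(t_j,\cdot)\ge c\kappa$ on an interval $I\subset[-\frac12,\frac12]$ of length $c\kappa$. Likewise $F(\cdot,t_l)\ge c\kappa$ on such an interval $I'$. By log-concavity $F\ge c\kappa$ on the rectangle $\frac12(t_j+I')\times\frac12(I+t_l)\subset[-1,1]^2$. Hence $\mu\ge c\kappa^3$, and Lemma~\ref{bary} gives $|J|\le4|z|^2\le C\log(e/\kappa)$.
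\end{proof}

\noindent\emph{Proof of Proposition~\ref{tool}.}
By Lemma~\ref{bary} applied to $A$ and to its complement, if $0<\mu<1$ then
\begin{equation}\label{level1}
\mu|z|^2\le2\mu\log(1/\mu)\le2q,\qquad \mu^2|z|^2=|\E Y\one_{\{Y\notin A\}}|^2\le2q^2\log(1/q).
\end{equation}
For $j\notin J$, Lemma~\ref{expo} gives $\beta_j$ with $|\beta_j|\le C|z_j|$ and
\begin{equation}\label{taylor}
h_j(\pm t)\le\mu\,(1\pm\beta_jt+C\beta_j^2),\qquad 1\le t\le4/3 .
\end{equation}

(a) By (\ref{taylor}) the indices outside $J$ contribute at least $-C\mu|z|^2\ge-C$ to $\Phi(\one_A)$. Lemma~\ref{offcenter} bounds the others.

(b) As $q<1/2$, the origin is interior to $A$. Let $\rho$ be the radial function of $A$. By (\ref{cone}), $\Phi(\one_A)=m\E[\rho(\Theta)^m;\rho(\Theta)<1]$. The set $B=A\cap-A$ has radial function $\rho_B(\theta)=\min\{\rho(\theta),\rho(-\theta)\}$, and $\Pu\{Y\in tB\}=\E\min\{t\rho_B(\Theta),1\}^m$. The right derivative of this at $t=1$ is
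\[
m\E[\rho_B(\Theta)^m;\rho_B(\Theta)<1]\le2\Phi(\one_A).
\]
By (\ref{LS}) it is at least $\frac12q'\log(1/q')$, where $q'=\Pu\{Y\notin B\}$. Since $q\le q'\le2q<1/e$, the claim follows.

(c) We may assume $q>0$. The term with index $j\in J$ is at most $h_j(t)+h_j(-t)$, so these terms add up to at most $C$. If $J\ne\emptyset$, then $\mu/2\le\mu|z_j|\le q$ for some $j$, or else $\mu=0$. Thus $q\ge1/3$ and this bound is sufficient.

For $j\notin J$, (\ref{taylor}) reads $1-h_j(\pm t)\ge q(1+y_\pm)$ with $y_\pm=(\mp\mu\beta_jt-C\mu\beta_j^2)/q$. Since $\sqrt{(1+y)_+}\ge1+y/2-y^2/2$ for all real $y$, the term with index $j$ is at most $C\mu z_j^2+C\mu^2z_j^2/q$. Sum over $j$ and use (\ref{level1}).
\hfill$\Box$\bigskip

Parts (a) and (b) together give, for every $A$,
\begin{equation}\label{ent}
q\log(e/q)\le8\Phi(\one_A)+Cq .
\end{equation}
They also have the following consequence for functions.

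\begin{corollary}\label{affine}
Let $G:\R^m\to[0,1]$ be log-concave and upper semicontinuous, with compact support, and let $\eps=1-\E G(Y)$. There is $a\in\R^m$ with $|a|\le C\eps$ and
\[
\E\big|G(Y)-(1-\eps)-\langle a,Y\rangle\big|\le64\,\Phi(G)+C\eps^{3/2}.
\]
In particular $\Phi(G)\ge-C\eps$.
\end{corollary}
\begin{proof}
With $A_\tau=\{G\ge\tau\}$ we have $\Phi(G)=\int_0^1\Phi(\one_{A_\tau})\,d\tau\ge-C$. So $a=0$ works unless $\eps$ is smaller than a numerical constant, which we now assume.

The convex set $\{G>G(0)\}$ misses the origin and so has probability at most $1/2$. Thus $G(0)\ge1-2\eps$. Also $\Pu\{G(Y)<1/2\}\le2\eps$, so $V=-\log G$ is finite near $0$. Let $b$ be a subgradient of $V$ at $0$, and write
\[
G=G_0e^{-U},\qquad G_0(y)=G(0)e^{-\langle b,y\rangle},\qquad U\ge0 .
\]
From $\eps\ge\E(1-e^{-\langle b,Y\rangle})_+\ge c\min\{|b|,1\}$ we get $|b|\le C\eps$.

Let $\kappa\in\{\frac14,\frac12\}$. Along a ray from the origin, $(G-\kappa)_+$ is positive on an initial interval, is locally absolutely continuous there, and can only jump down at its end. By convexity $r\frac{d}{dr}V(r\theta)\ge V(r\theta)-V(0)$. Integrating by parts in (\ref{cone}) we obtain
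\[
\Phi\big((G-\kappa)_+\big)\ge\E\big[(U+\langle b,Y\rangle)\,G;\,G>\kappa\big]\ge\E[UG;\,G>\kappa]-C\eps^{3/2}.
\]
For the last step note that $\E\langle b,Y\rangle=0$ and $0\le1-G\one_{\{G>\kappa\}}\le2(1-G)$, and use the Cauchy--Schwarz inequality.

For $\tau\le1/2$, Proposition~\ref{tool}(b) gives $\Phi(\one_{A_\tau})\ge\frac13\Pu\{G<\tau\}$. Now $\Phi(G)=\int_0^\kappa\Phi(\one_{A_\tau})\,d\tau+\Phi((G-\kappa)_+)$, and the two values of $\kappa$ yield
\[
\E[U;\,G>\tfrac14]\le4\Phi(G)+C\eps^{3/2},\qquad \Pu\{G\le\tfrac14\}\le12\Phi(G)+C\eps^{3/2}.
\]
Hence $\E\min\{U,1\}\le16\Phi(G)+C\eps^{3/2}$. Since $\E(G_0-1)^2\le C\eps^2$,
\[
\E|G_0-G|\le\E\,G_0\min\{U,1\}\le2\,\E\min\{U,1\}+C\eps^2 .
\]
Moreover $\E|G_0-G(0)(1-\langle b,Y\rangle)|\le C\eps^2$. Take $a=-G(0)b$. Replacing the constant term $G(0)$ by $\E G$ at most doubles the error.
\end{proof}

\section{Symmetric bodies contained in the cube}

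In this section $K\subset Q$ is a symmetric convex body, $X$ is uniform on $Q$, $R$ is the event $\{X\notin K\}$ and $p=\Pu(R)\in(0,\frac12)$. We shall prove the following.

\begin{proposition}\label{inner}
For every $0<\eta\le1/4$ there is $p_0(\eta)>0$, independent of $n$, such that $p\le p_0(\eta)$ and $\Lambda(K)\ge-\eta^8p$ imply
\[
d(K)\le C\eta^{1/4}p .
\]
\end{proposition}

We start with the marginals. The function $H_j(t)=\Pu(R\mid X_j=t)$ is even, and on $[0,1]$ it is non-decreasing and left-continuous. Write $H_j(t)=H_j(0)+\nu_j([0,t))$ with a measure $\nu_j$ on $[0,1)$, and let $d\nu(v)=v\sum_jd\nu_j(v)$. By Fubini's theorem,
\[
\Lambda(K)=2p-\Gamma,\qquad \Gamma:=\sum_j\int_0^1(3t^2-1)H_j(t)\,dt=\int(1-v^2)\,d\nu(v).
\]
For $0<\delta\le1/4$ let $s=1-\delta$, let $\bar H_j$ be the mean value of $H_j$ on $[0,s]$, and put
\[
\varphi_\delta=\nu([0,s)),\qquad \Gamma_\delta=\int_{[0,s)}(1-v^2)\,d\nu(v)\ge\delta\varphi_\delta .
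\]
Since $s(H_j(s)-\bar H_j)=\int_{[0,s)}v\,d\nu_j\ge0$, we have
\begin{gather}
\sum_js\big(H_j(s)-\bar H_j\big)=\varphi_\delta,\label{phi}\\
\sum_j\int_s^1(H_j-\bar H_j)\,dt=\frac\delta s\varphi_\delta+\int_{[s,1)}\frac{1-v}{v}\,d\nu
\le\frac{\Gamma-\Gamma_\delta}2+C\delta(\varphi_\delta+\Gamma).\label{edge}
\end{gather}

Next we freeze the coordinates near $\pm1$. Let $Z_j=X_j$ if $|X_j|>s$. Otherwise let $Z_j$ be the symbol $*$, and call $j$ \emph{free}. For $T\subset[n]=\{1,\dots,n\}$ and $S=[n]\setminus T$, let $\cF_T$ be generated by $X_S=(X_j)_{j\in S}$ and $(Z_j)_{j\in T}$, and put
\[
q_T=\Pu(R\mid\cF_T),\qquad u=\sqrt{q_T}.
\]
Given $\cF_T$, the free coordinates in $T$ are independent and uniform on $[-s,s]$. Let $A_T$ be the section of $K$ obtained by fixing all the other coordinates, dilated by $1/s$. Section 2 applies to $A_T$, with $q=q_T$. Averaging the definition of $\Phi$ gives
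\begin{equation}\label{flux}
\E\,\Phi(\one_{A_T})=\sum_{j\in T}s\big(H_j(s)-\bar H_j\big)\le\varphi_\delta .
\end{equation}

For fixed $X_S$ let $u=\sum_{B\subset T}u_B$ be the Efron--Stein decomposition with respect to the independent variables $Z_j$, $j\in T$ (see \cite{ES} or \cite[Ch.~8]{OD}). The terms are orthogonal, $u_B$ depends only on $X_S$ and $(Z_j)_{j\in B}$, and it has mean zero in each $Z_j$ with $j\in B$. Define
\[
\cR_\delta(T)=\sum_{B\subset T,\ |B|\ge2}(|B|-1)\,\E u_B^2 .
\]

\begin{lemma}\label{poincare}
For every $0<\delta\le1/4$ and $T\subset[n]$,
\[
\Gamma_\delta+2\cR_\delta(T)\le-\Lambda(K)+C\Big(\delta+\frac1{\log(1/p)}\Big)(\varphi_\delta+p+\Gamma).
\]
\end{lemma}
\begin{proof}
By (\ref{ent}) and (\ref{flux}),
\begin{equation}\label{ent2}
\E\,q_T\log(e/q_T)\le C(\varphi_\delta+p).
\end{equation}
Let $j\in T$. Fix all the variables except $Z_j$, and write $q(t)$ and $q_*$ for the values of $q_T$ at $Z_j=t$ and $Z_j=*$. The variance $\Var_j\,u$ with respect to $Z_j$ is at most
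\begin{multline*}
\frac12\int_{s<|t|\le1}\big(\sqrt{q(t)}-\sqrt{q_*}\big)^2dt\\
=\frac12\int_{s<|t|\le1}(q(t)-q_*)\,dt+\int_s^1\sqrt{q_*}\,\big(2\sqrt{q_*}-\sqrt{q(t)}-\sqrt{q(-t)}\big)\,dt .
\end{multline*}
The first integral on the right has expectation $\int_s^1(H_j-\bar H_j)$. The expectation of the second does not change if we multiply it by $\one_{\{j\text{ free}\}}/s$. After this we can sum over $j$ by Proposition~\ref{tool}(c), applied to $A_T$ at the point $t/s\le4/3$. Using (\ref{ent2}) we get
\begin{equation}\label{var}
p-\E u_\emptyset^2+\cR_\delta(T)=\sum_{j\in T}\E\,\Var_j\,u\le\sum_{j\in T}\int_s^1(H_j-\bar H_j)+C\delta(\varphi_\delta+p).
\end{equation}

Let $\pi_S=\Pu(R\mid X_S)$ and $\tau=p^{1/4}$. We always have $u_\emptyset^2\le\pi_S$. By the Cauchy--Schwarz inequality also
\[
u_\emptyset^2\le\E\big[q_T\log(e/q_T)\mid X_S\big]\ \E\big[1/\log(e/q_T)\mid X_S\big].
\]
When $\pi_S\le\tau$, Markov's inequality bounds the last factor by $\sqrt\tau+2/\log(1/\tau)\le C/\log(1/p)$. Thus
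\[
\E u_\emptyset^2\le\Pu(R\cap\{\pi_S>\tau\})+\frac{C(\varphi_\delta+p)}{\log(1/p)} .
\]
The events $\{\pi_S>\tau\}$ and $\{\pi_T>\tau\}$ are independent, and each has probability at most $p^{3/4}$. Hence
\[
\Pu(R\cap\{\pi_S>\tau\})+\Pu(R\cap\{\pi_T>\tau\})\le p+p^{3/2}.
\]
Add (\ref{var}) to the same inequality with $S$ and $T$ exchanged. The result is
\[
p+\cR_\delta(T)\le\sum_{j=1}^n\int_s^1(H_j-\bar H_j)+C\Big(\delta+\frac1{\log(1/p)}\Big)(\varphi_\delta+p),
\]
and (\ref{edge}) finishes the proof.
\end{proof}

\begin{lemma}\label{small}
Let $0<\delta\le1/4$. If $\Lambda(K)\ge-\delta^2p$ and $p$ is small enough in terms of $\delta$, then $\varphi_\delta\le C\delta p$ and $\cR_\delta(T)\le C\delta p$ for all $T$.
\end{lemma}
\begin{proof}
We have $\Gamma\le3p$. Let $k_0=\lceil\delta^{-2}\rceil$ and $\delta_k=\delta^{2k}$, and assume $1/\log(1/p)\le\delta_{k_0+1}$. The numbers $\Gamma_{\delta_k}$ increase with $k$, so $\Gamma_{\delta_{k+1}}-\Gamma_{\delta_k}\le3\delta^2p$ for some $1\le k\le k_0$. For this $k$,
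\[
\delta_{k+1}\varphi_{\delta_{k+1}}\le\delta^2\Gamma_{\delta_k}+(\Gamma_{\delta_{k+1}}-\Gamma_{\delta_k})\le6\delta^2p .
\]
Lemma~\ref{poincare} for $\delta_{k+1}$ gives $\delta\varphi_\delta\le\Gamma_\delta\le\Gamma_{\delta_{k+1}}\le C\delta^2p$. Lemma~\ref{poincare} for $\delta$ then bounds $\cR_\delta(T)$.
\end{proof}

\begin{lemma}\label{count}
Let $E$ be an event determined by $X$, with $0<\Pu(E)\le p'<\eta^2/2$. Then
\[
\sum_j\Pu\big\{\Pu(E\mid X_j)>\eta\big\}\le2p'/\eta .
\]
\end{lemma}
\begin{proof}
Otherwise there are events $E_j\subset\{\Pu(E\mid X_j)>\eta\}$, each depending only on $X_j$, with $b=\sum\Pu(E_j)\in(2p'/\eta,\eta]$. Let $N=\sum\one_{E_j}$. Since $N\one_E\le\one_E+\binom N2$, we get $\eta b\le p'+b^2/2\le p'+\eta b/2$, a contradiction.
\end{proof}

\noindent\emph{Proof of Proposition~\ref{inner}.}
Take $\delta=\eta^4$, so that Lemma~\ref{small} applies. Throughout, $p$ is small in terms of $\eta$.

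Let $w_j$ be $1/\eta$ times the length of $\{t\in[0,1]:H_j(t)>\eta\}$, and let $W_j=(1-w_j,1]$. By Lemma~\ref{count},
\[
w:=\sum_jw_j\le2p/\eta^2<\delta .
\]
Note that $H_j\le\eta$ on $[0,1-w_j]$. For each $j$ with $w_j>0$ define
\[
G_j(x)=\frac1{w_j}\int_{W_j}\one_K(x_1,\dots,x_{j-1},t,x_{j+1},\dots,x_n)\,dt,\qquad \eps_j=1-\E G_j(X).
\]
The indices with $w_j=0$ are omitted from all sums weighted by $w_j$. The function $G_j$ is log-concave, upper semicontinuous and independent of $x_j$. Moreover $\eps_j$ is the mean value of $H_j$ on $W_j$, so $\eps_j\le2\eta$.

Let $N$ be the number of $j$ with $|X_j|\in W_j$. It is a function of $Z=(Z_1,\dots,Z_n)$. We have $\sum w_j\eps_j=\E N\one_R$, and therefore
\begin{equation}\label{mass}
p-\Pu(R\cap\{N=0\})\le\sum_jw_j\eps_j\le p+w^2\le2p .
\end{equation}
We shall show that the $G_j$ are close to affine functions, and these will define the facets of a new parallelepiped.\medskip

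\noindent\emph{Step 1: the frozen coordinates hardly affect $G_j$.} For $j\in T$ let
\[
\rho_j(T)=\E\big|\E[G_j\mid\cF_T]-\E[G_j\mid X_S]\big| .
\]
We claim that, for every $T$,
\begin{equation}\label{rho}
\sum_{j\in T}w_j\rho_j(T)\le C\eta p .
\end{equation}
Let $\E_j$ denote integration in $Z_j$, and $\E_j'$ integration in all $Z_k$ with $k\in T\setminus\{j\}$. With $u=\sqrt{q_T}$ as above,
\[
u-\E_j'u=u^{(j)}+\E_j(u-\E_j'u),\qquad u^{(j)}=\sum_{B\ni j,\ |B|\ge2}u_B .
\]
The term $\E_j(u-\E_j'u)$ does not depend on $Z_j$ and has $L_2$-norm at most $\sqrt p$. Also $\sum_j\|u^{(j)}\|_2^2\le2\cR_\delta(T)$. As $0\le u\le1$, comparison with an independent copy gives $\E_j'|q_T-\E_j'q_T|\le4\E_j'|u-\E_j'u|$. By Jensen's inequality and the symmetry of $K$,
\[
w_j\rho_j(T)\le\E\big[|q_T-\E_j'q_T|;\ |X_j|\in W_j\big]\le4\sqrt{w_j}\,\|u^{(j)}\|_2+4w_j\sqrt p .
\]
The sum over $j$ is at most $C\sqrt{w\delta p}+4w\sqrt p\le C\eta p$.\medskip

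\noindent\emph{Step 2: the event $N=0$.} In this step and the next one $T=[n]$, and we write $q=q_T$ and $A=A_T$. We claim that
\begin{equation}\label{N0}
\Pu\{q>1/6,\ N=0\}\le C\eta p .
\end{equation}
Write $u=u_\emptyset+\sum_ju_{\{j\}}+u'$. Then $0\le u_\emptyset\le\sqrt p$ and $\E u'^2\le\cR_\delta([n])\le C\delta p$. Let $v_j=u_{\{j\}}\one_{\{|X_j|\notin W_j\}}$. When $|X_j|\notin W_j$ we have $\E[u\mid Z_j]\le\Pu(R\mid Z_j)^{1/2}\le\sqrt\eta$, so $|v_j|\le\sqrt\eta$. Further, $\sum|\E v_j|\le w$ and $\sum\E v_j^2\le p$. By independence,
\[
\E\Big(\sum_j(v_j-\E v_j)\Big)^4\le4\eta p+3p^2 .
\]
On the event in (\ref{N0}), one of $|u'|$ and $|\sum(v_j-\E v_j)|$ exceeds $1/10$. Markov's inequality proves the claim.\medskip

\noindent\emph{Step 3: given $Z$, each $G_j$ is almost affine.} By Proposition~\ref{tool}(a),(b) and (\ref{N0}),
\[
\E[\Phi(\one_A);N=0]\ge\tfrac13\Pu(R\cap\{N=0\})-C\eta p,\qquad \E[\Phi(\one_A);N\ge2]\ge-Cw^2 .
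\]
Together with (\ref{flux}) and Lemma~\ref{small}, this gives
\begin{equation}\label{N1}
\E[\Phi(\one_A);N=1]\le C\eta p-\tfrac13\Pu(R\cap\{N=0\}).
\end{equation}
Fix $(Z_k)_{k\ne j}$ and regard $G_j$ as a function of the free coordinates other than $j$, rescaled to $[-1,1]$. Let $\Phi_j$ be the value of $\Phi$ on this function, and let $1-\eps_j(Z)$ be its mean. Let $N_j$ be the number of $k\ne j$ with $|X_k|\in W_k$. Since $\Phi$ is linear and $K$ is symmetric,
\begin{equation}\label{split}
\E[\Phi(\one_A);N=1]=\sum_jw_j\,\E[\Phi_j;N_j=0].
\end{equation}

Let $\Omega_j=\{N_j=0,\ \eps_j(Z)\le2\eps_j\}$. Since $\E|\eps_j(Z)-\eps_j|=\rho_j([n])$,
\[
\E[\eps_j(Z);\Omega_j^c]\le2\rho_j([n])+w .
\]
On $\Omega_j$ let $a^j(Z)\in\R^n$ be a measurable choice of the vector given by Corollary~\ref{affine}, divided by $s$ and completed by zeros. Off $\Omega_j$ let $a^j(Z)=0$. Then $a^j(Z)$ does not depend on $Z_j$, it is supported on the free coordinates other than $j$, and $|a^j(Z)|\le C\eps_j$. Put
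\[
r_j=\E\big|G_j-(1-\eps_j)-\langle a^j(Z),X\rangle\big| .
\]
On $\Omega_j$ we use Corollary~\ref{affine}. Off $\Omega_j$ we use $\E[\,|G_j-1+\eps_j(Z)|\mid Z]\le2\eps_j(Z)$ and $\Phi_j\ge-C\eps_j(Z)$. We obtain
\[
r_j\le64\,\E[\Phi_j;N_j=0]+C\big(\eps_j^{3/2}+\rho_j([n])+w\big).
\]
Multiply by $w_j$ and add. By (\ref{mass}), (\ref{rho}), (\ref{N1}) and (\ref{split}),
\begin{equation}\label{r}
\sum_jw_jr_j+\Pu(R\cap\{N=0\})\le C\sqrt\eta\,p .
\end{equation}

\noindent\emph{Step 4: the slope does not depend on $Z$.} Fix $j$ and write $a_k$ for the coordinates of $a^j(Z)$. Let $T\ni j$, and let $\E_T$ denote integration in $(Z_k)_{k\in T}$. The conditional expectation of $\langle a^j(Z),X\rangle$ is $\sum_{k\in S}a_kX_k$ given $\cF_T$, and it is $\sum_{k\in S}(\E_Ta_k)X_k$ given $X_S$. Therefore
\[
\E\Big|\sum_{k\in S}(a_k-\E_Ta_k)X_k\Big|\le\rho_j(T)+2r_j .
\]
The coefficients are functions of $Z$ which vanish unless $k$ is free, and their Euclidean norm is at most $C\eps_j$. Khinchin's inequality, applied conditionally on $Z$, gives
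\begin{equation}\label{slope}
\sum_{k\in S}\E(a_k-\E_Ta_k)^2\le C\eps_j\big(\rho_j(T)+r_j\big).
\end{equation}

Now let $T$ be uniformly distributed among the subsets containing $j$, and let $\bar\rho_j$ be the mean of $\rho_j(T)$. Averaging (\ref{rho}) over all subsets gives $\sum w_j\bar\rho_j\le C\eta p$. An Efron--Stein component of $a_k$ which involves some $Z_l$ with $l\ne k$ contributes to the left side of (\ref{slope}) whenever $k\in S$ and $l\in T$. This has probability $1/4$. Hence
\[
\sum_k\E\big(a_k-\E[a_k\mid Z_k]\big)^2\le C\eps_j(\bar\rho_j+r_j).
\]
Here $\E[a_k\mid Z_k]=\bar a^j_k\one_{\{k\text{ free}\}}$, where $\bar a^j=\E a^j(Z)/s$ satisfies $|\bar a^j|\le C\eps_j$ and $\bar a^j_j=0$. The sum of $\bar a^j_kX_k$ over the indices which are not free has $L_2$-norm at most $\sqrt\delta\,|\bar a^j|$. So the affine function $\ell_j(x)=1-\eps_j+\langle\bar a^j,x\rangle$ satisfies
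\[
\E|G_j-\ell_j|\le r_j+C\sqrt{\eps_j(\bar\rho_j+r_j)}+C\sqrt\delta\,\eps_j .
\]
By the Cauchy--Schwarz inequality, (\ref{mass}) and (\ref{r}),
\begin{equation}\label{ell}
\sum_jw_j\,\E|G_j-\ell_j|\le C\eta^{1/4}p .
\end{equation}

\noindent\emph{Step 5: the new parallelepiped.} Let
\[
P=\big\{x\in\R^n:\ |x_j-w_j\langle\bar a^j,x\rangle|\le1-w_j\eps_j,\ \ j=1,\dots,n\big\},
\]
where the condition is $|x_j|\le1$ if $w_j=0$. The matrix $M$ with rows $w_j\bar a^j$ has trace zero and Hilbert--Schmidt norm at most $Cp$, so $|\log\det(I-M)|\le Cp^2$. By (\ref{mass}) and (\ref{r}),
\[
\frac12\le\lambda(P)=\frac{\prod_j(1-w_j\eps_j)}{\det(I-M)}\le1-p+C\sqrt\eta\,p .
\]

The upper constraint with index $j$ is $x_j\le1-w_j+w_j\ell_j(x)$. Consider the line through $X$ parallel to $e_j$. If its point with $x_j=1-w_j$ belongs to $K$, then $K$ ends on this line at $x_j=1-w_j+w_jG_j(X)$, and the constraint cuts off from $K$ a length of at most $w_j|G_j-\ell_j|$. The opposite case has probability $H_j(1-w_j)\le\eta$, and then the length is at most $w_j|1-\ell_j|$ because $K\subset Q$. Since $\|1-\ell_j\|_2\le C\eps_j$, symmetry and (\ref{ell}) give
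\[
\lambda(K\setminus P)\le\sum_jw_j\big(\E|G_j-\ell_j|+C\sqrt\eta\,\eps_j\big)\le C\eta^{1/4}p .
\]
Finally $\lambda(K\triangle P)=2\lambda(K\setminus P)+\lambda(P)-\lambda(K)\le C\eta^{1/4}p$.
\hfill$\Box$

\section{Isotropy constant of bodies near a parallelepiped}

We now drop the assumption $K\subset Q$.

\begin{theorem}\label{main}
There is a numerical constant $c_0>0$ such that for every $n$, every symmetric convex body $K\subset\R^n$ with $d(K)\le c_0$ satisfies
\[
\big(\sqrt{12}\,L_K\big)^n\le1-c_0\,d(K).
\]
\end{theorem}

In the next lemma we truncate $K$ to a box, with an error which decays exponentially in the size of the enlargement.

\begin{lemma}\label{trunc}
Let $K$ be a symmetric convex body with $0<d:=\lambda(K\triangle Q)\le c$. There are $b_j\ge0$ with $\sum b_j\le Cd$ such that for every $M\ge1$ the body $K_M=\{x\in K:|x_j|\le1+Mb_j\text{ for all }j\}$ satisfies
\[
\lambda(K\setminus K_M)\le Ce^{-cM}d,\qquad \int_{K\setminus K_M}(3|x|^2-n)\,d\lambda\le Ce^{-cM}d .
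\]
\end{lemma}
\begin{proof}
Let $f_j(t)=2^{1-n}\Vol_{n-1}(K\cap\{x_j=t\})$, an even log-concave function. Let $\alpha_j$ and $\beta_j$ be the lengths of $\{t\in[0,1]:f_j(t)<3/4\}$ and $\{t>1:f_j(t)>1/4\}$. Lemma~\ref{count} with $\eta=1/4$ gives $\sum\alpha_j\le8d$.

Since $d$ is small, the uniform probability on $K$ gives mass at least $c$ to $\{|\langle x,\theta\rangle|\ge c\}$ for every unit vector $\theta$. So $\Cov(K)\ge cI$, and the two-dimensional marginals of $K$ have density at most $C$. Take $0\le\beta_j'\le\beta_j$, put $\beta'=\sum\beta_j'$, and let $N(x)$ be the number of $j$ with $1<|x_j|<1+\beta'_j$. Integrating $N\le\one_{\{N\ge1\}}+\binom N2$ over $K$ gives $\beta'/4\le d+C\beta'^2$. As $\beta'$ can be any number in $[0,\sum\beta_j]$ and $d$ is small, $\sum\beta_j\le8d$.

Let $b_j=2(\alpha_j+\beta_j)$, so that $\sum b_j\le32d\le1$. If $b_j=0$, then $f_j$ jumps at $1$, and log-concavity implies that $|x_j|\le1$ on $K$. If $b_j>0$, then $f_j(1-b_j)\ge3/4$ and $f_j(1+b_j)\le1/4$, whence
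\[
f_j(1+\sigma b_j)\le3^{-\sigma/2},\qquad\sigma\ge1 .
\]
Let $F_{j,\sigma}=K_\sigma\cap\{x_j=1+\sigma b_j\}$. Splitting $K\setminus K_M$ according to the index which maximizes $(|x_j|-1)/b_j$, we have for every even continuous function $g$
\begin{equation}\label{layers}
\int_{K\setminus K_M}g\,d\lambda=\sum_{j:\,b_j>0}b_j\int_M^\infty2^{1-n}\int_{F_{j,\sigma}}g\ d\Vol_{n-1}\,d\sigma .
\end{equation}
Put $\tau=2^{1-n}\Vol_{n-1}(F_{j,\sigma})\le3^{-\sigma/2}$. Taking $g=1$ proves the first estimate.

For the second one let $\tau>0$ and $r_k=1+\sigma b_k$. For $k\ne j$ let $r_kz_k$ be the $k$-th coordinate of the barycenter of $F_{j,\sigma}$. By Lemma~\ref{expo}, the mean of $3x_k^2$ on $F_{j,\sigma}$ is at most $r_k^2(1+Cz_k^2)$. By Lemma~\ref{bary}, applied in the box $\prod_{k\ne j}[-r_k,r_k]$, we have $\sum z_k^2\le2\sigma+2\log(1/\tau)$. Also $r_k\le2\sigma$ and $\sum(r_k^2-1)\le3\sigma^2$. So the mean of $3|x|^2-n$ on $F_{j,\sigma}$ is at most $C\sigma^3\log(e/\tau)$. As $\tau\log(e/\tau)\le2\sqrt\tau$, the second estimate follows from (\ref{layers}).
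\end{proof}

\noindent\emph{Proof of Theorem~\ref{main}.}
We first choose a large numerical constant $M$, and then $c_0$ small in terms of $M$. The constants $c,C$ below depend on neither. Suppose that $K$ is a counterexample. Then $d(K)>0$, and after a linear map $d:=\lambda(K\triangle Q)$ lies between $d(K)$ and $2d(K)$.

Let $D$ be the diagonal matrix with entries $1+Mb_j$, where the $b_j$ come from Lemma~\ref{trunc}. Put
\[
K'=D^{-1}K_M\subset Q,\qquad p=1-\lambda(K')\le CMd .
\]
Clearly $d(K')\le p$. A parallelepiped which is almost optimal for $K_M$ has $\lambda$-measure at least $1/2$. Hence
\[
d/2\le d(K)\le d(K')+Ce^{-cM}d ,
\]
and for large $M$ we have
\begin{equation}\label{lower}
p\ge d(K')\ge d/4 .
\end{equation}

We assumed that $(\sqrt{12}L_K)^n>1-c_0d(K)$. Since $\lambda(D^{-1}K)\le2$, inequality (\ref{linear}) for $D^{-1}K$ gives $\Lambda(D^{-1}K)\ge-8c_0d$. As $|D^{-1}x|\le|x|$ and $\det D\ge1$, Lemma~\ref{trunc} gives $\Lambda(D^{-1}K)-\Lambda(K')\le Ce^{-cM}d$. By (\ref{lower}),
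\[
\Lambda(K')\ge-\big(32c_0+Ce^{-cM}\big)p\ge-M^{-64}p
\]
if $M$ is large and $c_0$ is small. Proposition~\ref{inner} with $\eta=M^{-8}$ now yields $d(K')\le CM^{-2}p\le Cd/M$. For large $M$ this contradicts (\ref{lower}).
\hfill$\Box$\bigskip

If $P\subset(1+t)K$ and $K\subset P$, then $d(K)\le nt$. Thus we obtain the following.

\begin{corollary}\label{local}
Every symmetric convex body $K\subset\R^n$ whose Banach--Mazur distance to the cube is less than $1+c_0/n$ satisfies $L_K\le1/\sqrt{12}$, with equality only for parallelepipeds. In particular, in every dimension the cube is a strict local maximizer of the isotropy constant among centrally symmetric convex bodies, up to affine equivalence.
\end{corollary}

\begin{remark}
The order of the estimate in Theorem~\ref{main} is the right one. For fixed $n$, a body with $\lambda(K\triangle Q)$ small lies in $2Q$, and so $(\sqrt{12}L_K)^n\ge1-C_nd(K)$. The power $n$ cannot be removed either, since $(\sqrt{12}L_K)^n$ is unchanged when $K$ is multiplied by a cube. For instance, the product of an octahedron and $Q_{n-3}$ has $(\sqrt{12}L_K)^n=6(3/10)^{3/2}\approx0.986$ for all $n\ge3$.
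\end{remark}

\section{A result for log-concave densities}

Let $h(f)=-\int f\log f$ be the entropy of a probability density $f$. Fradelizi and Mar\'in Sola showed that the symmetric strong slicing conjecture in all dimensions is equivalent to the inequality below for all even log-concave densities (see \cite[Section 1]{KM}). Theorem~\ref{main} gives its local form.

\begin{corollary}\label{entropy}
Let $f$ be an even log-concave probability density on $\R^n$, and suppose that $\|f-\one_P/\Vol_n(P)\|_1<c_0$ for a symmetric parallelepiped $P$. Then
\[
h(f)\ge\frac12\log\det\big(12\,\Cov(f)\big).
\]
\end{corollary}

The proof is the usual lifting of a density to bodies of growing dimension.

\begin{proof}
We may assume $P=Q_n$. Write $f=2^{-n}e^{-V}$ with $V$ even, convex and lower semicontinuous. For large $m$,
\[
K^{(m)}=\big\{(x,y)\in\R^n\times\R^m:\ \|y\|_\infty\le1-V(x)/m\big\}
\]
is a symmetric convex body. The functions $f_m=2^{-n}(1-V/m)_+^m$ are at most $f$ and tend to $f$ pointwise. The fibers of $K^{(m)}$ are concentric cubes, so
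\[
\lambda(K^{(m)})=\int f_m\to1,\qquad \lambda(K^{(m)}\triangle Q_{n+m})=\|f_m-2^{-n}\one_{Q_n}\|_1 .
\]
The last quantity is less than $c_0$ for large $m$, and then Theorem~\ref{main} gives $\det(3\Cov(K^{(m)}))\le\lambda(K^{(m)})^2$.

Let $\E_m$ denote the mean with respect to the normalization of $f_m$. The matrix $\Cov(K^{(m)})$ is block diagonal. Its first block tends to $\Cov(f)$, and its second block is $\frac13\E_m(1-V/m)^2\,I_m$. By dominated convergence,
\[
\big(\E_m(1-V/m)^2\big)^m\to\exp\Big(-2\int Vf\Big)=4^ne^{-2h(f)}.
\]
In the limit we get $\det(12\,\Cov(f))\,e^{-2h(f)}\le1$.
\end{proof}

\end{document}
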